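# Determinants and Torsion in Finite Covers of Cubulated Hyperbolic Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tree entropy is the logarithm of a Fuglede–Kadison determinant and is also a limit of normalized logarithms of finite determinants. For matrices other than graph Laplacians, such convergence can fail. We prove that every cubulated hyperbolic group has a cofinal chain of finite-index subgroups along which it holds for all integer matrices at once. Along the same chain, the alternating growth rate of homology torsion of every finite $\ell^2$-acyclic complex equals its $\ell^2$-torsion. In particular, closed arithmetic hyperbolic manifolds of simplest type, in every odd dimension at least five, have towers of covers with exponential growth of torsion in integral homology.

## 1. Introduction

Kirchhoff's theorem expresses the number of spanning trees of a finite graph as a determinant. The same number is the order of the torsion in the cokernel of the Laplacian. Lyons (2005, 2010) showed that when finite graphs of bounded average degree converge locally, the normalized logarithms of these numbers converge to the tree entropy of the limit. He identified that entropy with the logarithm of a Fuglede–Kadison determinant.

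One would like the same convergence for the boundary maps of a complex, and indeed for every integer matrix over a group ring; see Question 13.52 of Lück (2002). It is known for virtually cyclic groups, and for $\mathbb Z^d$ along suitable sequences (Lück, 2016; Lê, 2014; Dimitrov, 2016). Kammeyer (2026) showed that it can fail along a chain of normal subgroups of the Heisenberg group.

The chief motivation is the growth of torsion in homology. Bergeron and Venkatesh (2013), Lück (2016) and Lê (2018) conjectured, in various forms, that this growth is governed by $\ell^2$-torsion. It should then be exponential for closed hyperbolic manifolds of odd dimension. Bergeron and Venkatesh proved exponential growth for strongly acyclic coefficients, where there is a uniform spectral gap. With coefficients in $\mathbb Z$, there is no gap. In dimension three, Lê proved the conjectured upper bound, and Liu (2020) found finite covers whose Alexander polynomials have Mahler measure greater than 1. The choice of covers matters: Guo (2026) constructed cofinal towers of hyperbolic link complements with no torsion.

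We prove that for every cubulated hyperbolic group, one cofinal chain of finite-index subgroups gives the predicted limits for all determinants and for the torsion of all $\ell^2$-acyclic complexes. This yields exponential torsion growth with integer coefficients for hyperbolic manifolds of dimensions $5,7,9,\dots$, where we know of no earlier example. Our subgroups need not be normal or congruence subgroups. For torsion, we determine the alternating sum over all degrees, rather than each degree separately.

Section 2 collects the results that we use. The main theorem is Theorem 3.1, which we deduce from a statement about averages over characters, Theorem 3.3. Section 4 reduces that statement to matrices $1-T$ in which every cycle of $T$ is positive for a lexicographic order coming from walls. Section 5 bounds their determinants below by a capacity and proves that this capacity is lower semicontinuous. In Section 6, we treat the walls one at a time to reach a virtually free quotient, and then pass to finite covers.

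## 2. Background

Integrals over compact groups are taken with respect to Haar probability measure.

The $k\times k$ matrices over the von Neumann algebra $\mathcal N\Gamma$ of a group $\Gamma$ carry a trace with $\operatorname{Tr}1=k$. For an operator $A$ affiliated with this or any other finite von Neumann algebra, let $\mu_{|A|}$ be the spectral measure of $|A|$, and put $\Psi(A):=\operatorname{Tr}\log^+|A|$. When $\Psi(A)<\infty$, define
$$\operatorname{Det}A:=\exp\int_{[0,\infty)}\log s\,d\mu_{|A|}(s),\qquad \Phi(A):=\int_{|z|=1}\log\operatorname{Det}(1-zA)\,dz .$$
Write $\operatorname{Det}'A$ when the first integral is taken over $(0,\infty)$. For a finite matrix, $\det'$ is the product of the non-zero singular values, and $\Phi$ is the sum of $\log^+|\lambda|$ over the eigenvalues.

By Section 2 of Haagerup and Schultz (2007) and Section 4 of Fack and Kosaki (1986), $\operatorname{Det}$ is multiplicative, $\log\operatorname{Det}$ and $\Phi$ are additive over the diagonal blocks of a block-triangular operator, and
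$$0\le\Phi(A)\le\Psi(A),\qquad\Phi(A^n)=n\Phi(A),\qquad\Psi(AB)\le\Psi(A)+\Psi(B).\tag{2.1}$$
If $A$ is block triangular with block-diagonal part $EA$, then
$$\Psi(EA)\le\Psi(A).\tag{2.2}$$
Indeed, $\Psi(EA)=\Phi(UA)$ for a block-diagonal unitary $U$ that makes $U\,EA$ positive.

The **graph** of a square matrix $T$ over $\mathbb C\Gamma$ has an edge from $x$ to $y$, labeled $g$, for each $g$ in the support of $T_{xy}$. A **cycle** is a closed directed walk of positive length. A homomorphism on $\Gamma$ is evaluated on a walk by applying it to the product of the labels. The labels define a $\Gamma$-cover $\widetilde{\mathcal G}$ of the graph, on which $T$ is a weighted adjacency operator.

For $H\le\Gamma$ of finite index, $\operatorname{res}_HA$ denotes the operator $A$ regarded as a matrix over $H$. Restriction multiplies $\Phi$, $\log\operatorname{Det}'$ and the von Neumann rank $\operatorname{rk}$ by $[\Gamma:H]$.

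A hyperbolic group is **cubulated** if it acts properly and cocompactly on a CAT(0) cube complex. We call a group **special** if it is hyperbolic and is the fundamental group of a compact special cube complex. Cubulated hyperbolic groups are virtually special (Agol, 2013). Special groups embed in right-angled Artin groups, and their quasiconvex subgroups are separable and are retracts of finite-index subgroups (Haglund and Wise, 2008).

A special group $\Gamma$ is locally indicable. Hence the division closure $D(\Gamma)$ of $\mathbb C\Gamma$ among the affiliated operators is a skew field, and $\operatorname{rk}$ is rank over $D(\Gamma)$ (Jaikin-Zapirain and López-Álvarez, 2020). Restriction takes $D(\Gamma)$ to matrices over $D(H)$. If $\xi:\Gamma\to\mathbb Z^r$ has kernel $K$, then $D(\Gamma)$ is the Ore field of fractions of the crossed product $D(K)*\Gamma/K$ (Lück, 2002, Chapter 10). Its elements therefore expand as Malcev–Neumann series over $D(K)$. We always order $\mathbb Z^r$ lexicographically.

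A finite family of quasiconvex subgroups $B_i$ of a special group $\Gamma$ is **malnormal** if $B_i\cap gB_jg^{-1}=1$ unless $i=j$ and $g\in B_i$. In that case, $\Gamma$ is hyperbolic relative to the family. A **filling** is the quotient by the normal closure $K$ of finite-index normal subgroups of the $B_i$. Each of the following holds for all sufficiently deep fillings, meaning those whose chosen subgroups lie in suitable finite-index subgroups.

- **(F1)** The group $\Gamma/K$ is hyperbolic and virtually special (Wise, 2021; Agol, Groves and Manning, 2016).
- **(F2)** A given quasiconvex subgroup that meets all conjugates of the $B_i$ trivially embeds in $\Gamma/K$ with quasiconvex image (Agol, Groves and Manning, 2009, Section 4).
- **(F3)** Fix $g_j\in\Gamma$, indices $i_j$ and finite sets $S_j\subset B_{i_j}$ for $1\le j\le s$. If no product $g_1b_1\cdots g_sb_s$ with $b_j\in B_{i_j}\setminus S_j$ equals 1, then no such product with $b_j\in B_{i_j}\setminus S_jK$ lies in $K$ (Groves and Manning, 2023, Theorem 6.4).

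## 3. Determinants and Torsion

A decreasing sequence of finite-index subgroups is **cofinal** if every finite-index subgroup contains one of its terms. For a matrix $A$ over $\mathbb ZG$, let $A_H$ be the finite matrix by which it acts on the cosets of $H$. A finite based free $\mathbb ZG$-chain complex $(C,\partial)$ is **$\ell^2$-acyclic** if all its $\ell^2$-Betti numbers vanish. Its **$\ell^2$-torsion** is
$$\rho^{(2)}(C):=\sum_p(-1)^{p+1}\log\operatorname{Det}'\partial_p .$$

**Theorem 3.1.** *Every cubulated hyperbolic group $G$ has a cofinal sequence of finite-index subgroups $G_n$ with the following properties.*

*(i) For every matrix $A$ over $\mathbb ZG$,*
$$\lim_{n\to\infty}\frac{\log\det'A_{G_n}}{[G:G_n]}=\log\operatorname{Det}'A .$$

*(ii) For every finite based free $\ell^2$-acyclic $\mathbb ZG$-chain complex $C$,*
$$\lim_{n\to\infty}\sum_p(-1)^p\,\frac{\log\big|\operatorname{Tor}H_p(\mathbb Z\otimes_{\mathbb ZG_n}C)\big|}{[G:G_n]}=\rho^{(2)}(C).$$

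A closed hyperbolic manifold $M$ of dimension $2s+1$ is $\ell^2$-acyclic. Its $\ell^2$-torsion is $(-1)^sc_s\operatorname{vol}M$, where $c_s>0$ depends only on $s$ and $c_2=31/(45\pi^2)$; see Section 3.5 of Lück (2002). Closed arithmetic hyperbolic manifolds of simplest type exist in all dimensions and have cubulated fundamental groups (Bergeron, Haglund and Wise, 2011). Thus, we obtain the following.

**Corollary 3.2.** *Let $M$ be a closed orientable hyperbolic manifold of dimension $2s+1\ge5$ with cubulated fundamental group. There is a tower of finite covers $M_n$, with injectivity radius tending to infinity, such that*
$$\lim_{n\to\infty}\sum_p(-1)^{p+s}\,\frac{\log|\operatorname{Tor}H_p(M_n;\mathbb Z)|}{\operatorname{vol}M_n}=c_s>0 .$$
*In dimension five, therefore,*
$$\liminf_{n\to\infty}\frac{\log|\operatorname{Tor}H_2(M_n;\mathbb Z)|}{\operatorname{vol}M_n}\ge\frac{31}{45\pi^2}.$$

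To prove Theorem 3.1, we first allow a torus of characters. Let $H\le\Gamma$ have finite index and let $\psi:H\to\mathbb Z^d$ be onto. For a unitary character $\chi$ of $\mathbb Z^d$, let $A_\chi$ be the complex matrix obtained by applying $\chi\circ\psi$ to $\operatorname{res}_HA$.

**Theorem 3.3.** *Let $\Gamma$ be special, and let finitely many matrices over $\mathbb C\Gamma$ be given. There are pairs $(H_j,\psi_j)$, with $H_j$ eventually contained in every finite-index subgroup, such that each given matrix $A$ satisfies $\operatorname{rank}A_\chi=[\Gamma:H_j]\operatorname{rk}A$ for a.e. $\chi$ and*
$$\lim_{j\to\infty}\frac1{[\Gamma:H_j]}\int\log{\det}'A_\chi\,d\chi=\log\operatorname{Det}'A .$$

*Proof of Theorem 3.1.* There are countably many matrices and complexes. It therefore suffices to approximate finitely many of the limits by one subgroup inside a prescribed finite-index subgroup. By restriction, we may assume that $G$ is special. Apply Theorem 3.3 to the given matrices and boundary maps, fix a late pair $(H,\psi)$, and put $H(q):=\psi^{-1}(q\mathbb Z^d)$. Then $A_{H(q)}$ is unitarily equivalent to $\bigoplus_{\chi^q=1}A_\chi$.

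Let $P(\chi)$ be the sum of the squared moduli of the minors of $A_\chi$ whose size is the generic rank. This is a non-zero integer Laurent polynomial, equal to $(\det'A_\chi)^2$ wherever it does not vanish. Theorem 1 of Dimitrov (2016) states that for every non-zero integer Laurent polynomial,
$$\lim_{q\to\infty}q^{-d}\sum_{\chi^q=1,\ P(\chi)\ne0}\log|P(\chi)|=\int\log|P|\,d\chi .$$
(As explained there, this also follows from Habegger (2018).) Call the omitted characters *bad*. They form a Galois-invariant set of size $O(q^{d-1})$. The product of $(\det'A_\chi)^2$ over them is thus a positive integer at most $\exp O(q^{d-1})$. This proves (i).

For (ii), let $R_p$ be the covolume of the free part of the $p$th homology group in the space of harmonic chains. The alternating sum of logarithms of torsion orders differs from $\sum_p(-1)^{p+1}\log\det'\partial_p$ by at most $\sum_p|\log R_p|$; see Section 2 of Bergeron and Venkatesh (2013).

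By the assertion about ranks, the harmonic chains lie in the sum $E$ of the isotypic components of the characters that are bad for some boundary map. The orthogonal projection onto $E$ has entries in $q^{-d}\mathbb Z$. Hence the integer chains in $E$ form a lattice of rank $O(q^{d-1})$ and covolume at most $\exp O(q^{d-1}\log q)$.

Boundary maps have bounded norm, and integer lattices have covolume at least 1. The same bound therefore holds for the sublattice of cycles, and for its projection to the harmonic chains. That projection has finite index in the lattice defining $R_p$, so $\log R_p\le o(q^d)$. The same argument for the dual complex bounds $-\log R_p$. ∎

The rest of the paper proves Theorem 3.3.

## 4. Ordered Matrices

Call an action of a special group on a tree **malnormal** if it is cocompact and without inversions, its edge stabilizers are quasiconvex, and no non-trivial element fixes two edges. A homomorphism $\xi:\Gamma\to\mathbb Z$ is a **wall class** if some malnormal action admits a function $h$ on vertices with $h(gv)=\xi(g)+h(v)$. Wall classes restrict to wall classes on finite-index subgroups. On a free group, every homomorphism to $\mathbb Z$ is a wall class.

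A matrix $T$ is **ordered** by a list of wall classes $\xi=(\xi_1,\dots,\xi_r)$ if $\xi$ is lexicographically positive on every cycle. It is **graded** if some homomorphism $\varphi:\Gamma\to\mathbb Z$ sends every cycle to its length. Both properties pass to restrictions. If $T$ is graded, then twisting it by $z^\varphi$ gives a diagonal conjugate of $zT$, whence $\log\operatorname{Det}(1-T)=\Phi(T)$.

We begin with a version of the residual property of Agol (2008).

**Lemma 4.1.** *A special group has a finite-index subgroup $\Gamma_0$ with finite-index normal subgroups $\Gamma_0\ge\Gamma_1\ge\cdots$ of trivial intersection, and lists of wall classes $\xi^l:\Gamma_l\to\mathbb Z^{r_l}$, such that $\ker\xi^l\le\Gamma_{l+1}$ and $\xi^{l+1}$ begins with the restriction of $\xi^l$.*

*Proof.* A separable quasiconvex subgroup of a torsion-free hyperbolic group is malnormal in some finite-index subgroup (Hruska and Wise, 2009, Section 9). Thus, the special complex has a finite regular cover $X_0$ in which each hyperplane subgroup is malnormal. In every finite cover of $X_0$, intersection number with a hyperplane is then a wall class.

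Given $X_l$ with fundamental group $\Gamma_l$, let $\Gamma_{l+1}$ consist of the loops crossing each hyperplane of $X_l$ an even number of times. These subgroups are normal in $\Gamma_0$. Let $\xi^l$ list the classes of the hyperplanes of $X_0,\dots,X_l$.

To see that the intersection is trivial, take a combinatorial geodesic from $x$ to $gx\ne x$ in the universal cover. Suppose it crosses some hyperplane $W$ of $X_l$ twice, and choose a closest such pair of crossings. Close up the segment between them by any path in $W$.

If the crossings have the same direction, this loop has odd intersection number with $W$. Otherwise, because the geodesic spells a reduced word in the right-angled Artin group of $X_l$, the segment crosses a hyperplane disjoint from $W$. By minimality, it does so exactly once. In either case, the loop does not lie in $\Gamma_{l+1}$, so the two crossings belong to distinct hyperplanes of $X_{l+1}$. Hence all crossings belong to distinct hyperplanes of $X_l$ for large $l$, and then $g\notin\Gamma_{l+1}$. ∎

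The next proof adapts the leading-term method of Kielak (2020). We need a lexicographic order and a rational expansion.

**Proposition 4.2.** *Let $y$ be a matrix over $D(\Gamma)$, where $\Gamma$ is special. There are a finite-index subgroup $\Gamma'$ and matrices $u,T,v$ over $\mathbb C\Gamma'$, with $T$ ordered and graded, such that $\operatorname{res}_{\Gamma'}y=u(1-T)^{-1}v$.*

*Proof.* Use the notation of Lemma 4.1, and put $K_l:=\ker\xi^l$. Call a matrix over $D(\Gamma_i)$ **$i$-rational** if it equals $u(1-T)^{-1}v$ for matrices over $\mathbb C\Gamma_i$ with $T$ ordered by $\xi^i$. Regard $u$ and $v$ as edges entering and leaving the graph of $T$. Call a walk from an entrance to an exit *complete*.

Every walk decomposes into a simple path and simple cycles. The values of $\xi^i$ on walks therefore form a well-ordered set, and each is taken finitely often. So $1-T$ is invertible, and the Malcev–Neumann expansion of $u(1-T)^{-1}v$ is the sum over complete walks. Joining graphs in parallel or in series shows that sums and products of $i$-rational matrices are $i$-rational. Their restrictions to $\Gamma_{i+1}$ are $(i+1)$-rational.

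We shall also use truncation. For $l\le i$ and $\alpha\in\mathbb Z^{r_l}$, the sum over complete walks with $\xi^l=\alpha$ is $i$-rational, with a presentation having only such complete walks. The same holds for $\xi^l>\alpha$. Indeed, $\xi_1$ is bounded below on walks. Thus a counter with finitely many states, attached to the vertices, decides whether a complete walk has $\xi_1$ less than, equal to, or greater than $\alpha_1$. In the graph for equality, delete the vertices that lie on no complete walk. Then $\xi_1$ vanishes on cycles, and we continue with $\xi_2$.

Let $\mathcal R_l^i$ consist of the $x\in D(\Gamma_l)$ whose restriction to $\Gamma_i$ is $i$-rational. The union $\mathcal R_l:=\bigcup_{i\ge l}\mathcal R_l^i$ is a ring containing $\mathbb C\Gamma_l$. Index the restricted matrices by coset representatives $t_p$, and give a group element $g$ in entry $(p,q)$ the degree $\xi^l(t_p^{-1}gt_q)$.

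For $0\ne x\in\mathcal R_l^i$, let $\bar x\in D(K_l)g$ be its lowest term with respect to $\xi^l$. Write $xb=a$ with $a,b\ne0$ in the crossed product. Since $\operatorname{res}\bar b$ is homogeneous and invertible, the part of lowest degree of $\operatorname{res}x$ is $\operatorname{res}\bar x$. By truncation, $\bar x\in\mathcal R_l^i$.

If $\bar x$ is a unit of $\mathcal R_l$, then so is $x$. To see this, note that $w:=1-\bar x^{-1}x\in\mathcal R_l$ has only terms of positive degree. By truncation, a restriction of $w$ has a presentation whose complete walks all have positive degree. Joining its exits to its entrances gives an ordered presentation of the restriction of $(1-w)^{-1}$.

The restriction of $\bar xg^{-1}\in D(K_l)$ to $\Gamma_{l+1}$ is diagonal, with conjugates of $\bar xg^{-1}$ as entries. Call these the *children* of $x$. If they are units of $\mathcal R_{l+1}$, then $x$ is a unit of $\mathcal R_l$. The children lie in $\mathcal R_{l+1}^i$ when $l<i$, and in $\mathbb C\Gamma_{i+1}$ when $l=i$. Because the $\Gamma_l$ are normal with trivial intersection, all sufficiently late descendants of a group-ring element are monomials, hence units. Therefore $\mathcal R_0$ is a skew field, and so equals $D(\Gamma_0)$.

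This gives the presentation with $T$ ordered. There are finitely many simple cycles, so some integer combination $\varphi$ of the wall classes is at least the length on every cycle. After adding a coboundary, we have $\varphi(e)\ge1$ on every edge $e$. Subdividing $e$ into $\varphi(e)$ edges makes $T$ graded. ∎

**Lemma 4.3.** *Suppose that for every finite-index subgroup $\Gamma'$ of a special group $\Gamma$, every ordered graded matrix $T$ over $\mathbb C\Gamma'$ satisfies*
$$\sup_{H,\psi}\frac1{[\Gamma':H]}\int\Phi(T_\chi)\,d\chi\ge\Phi(T).\tag{4.1}$$
*Then Theorem 3.3 holds for $\Gamma$.*

*Proof.* In each given $A$, choose an invertible square submatrix $a$ of size $\operatorname{rk}A$ over $D(\Gamma)$. Apply Proposition 4.2 to the direct sum of their inverses. After restriction, we may assume that $a^{-1}=u(1-T)^{-1}v$, with the same $T$ for all $a$.

Apply (4.1) to the restrictions of $T$ to a cofinal sequence, and adjoin the grading $\varphi$ to each $\psi$. We obtain pairs $(H_j,\psi_j)$ with
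$$\liminf_j\frac1{[\Gamma:H_j]}\int\log|\det(1-T_\chi)|\,d\chi\ge\log\operatorname{Det}(1-T).\tag{4.2}$$
For every fixed matrix $Y$, the averaged and normalized singular-value distributions of $Y_\chi$ converge weakly to $\mu_{|Y|}$, since each even moment is eventually correct. Thus (4.2) says that $\log s$ is uniformly integrable for these distributions when $Y=1-T$.

The equation $au(1-T)^{-1}v=1$ is an identity between formal sums over walks. So is the vanishing of the Schur complement of $a$ in $A$. These sums converge when evaluated at $\chi z^\varphi$ for small $z$. By rationality, both identities hold for a.e. $\chi$. This gives the asserted rank of $A_\chi$.

The non-zero singular values of $A_\chi$ dominate those of $a_\chi$. The singular values of $a_\chi^{-1}$ are dominated, up to a fixed factor, by those of $(1-T_\chi)^{-1}$. Hence the logarithms of the non-zero singular values of $A_\chi$ are uniformly integrable as well, and the limit follows. ∎

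## 5. Capacity

Let $T$ be a square matrix over $\mathbb C\Gamma$, with $\Gamma$ special. A **cut** for $T$ consists of an orientation-preserving malnormal action on an oriented tree $\mathcal T$ and an equivariant map $\widetilde{\mathcal G}\to\mathcal T$. The map must send each edge either to a vertex or, preserving orientation, onto an edge. Edges of the second kind are **sites**. Let $k$ be the number of their orbits.

The orientation defines a height function on $\mathcal T$, equivariant with respect to a homomorphism $\eta:\Gamma\to\mathbb Z$. The height of an edge is that of its tail.

**Lemma 5.1.** *Let $\xi\ne0$ be a wall class that is non-negative on the cycles of $T$. For all large $n\in\xi(\Gamma)$, the restriction of $T$ to $\xi^{-1}(n\mathbb Z)$ has a cut with $\eta=\xi/n$ and with $k$ bounded independently of $n$.*

*Proof.* There is a $\xi$-equivariant integer function $\lambda$ on the vertices of $\widetilde{\mathcal G}$ that is non-decreasing along edges. Map those vertices equivariantly, by $f$, to the tree that defines $\xi$. Then $h\circ f-\lambda$ is bounded, and neighbors are mapped a bounded distance apart.

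Take a large constant $D$ and $n>10D$. Let $F_j$ be the subforest spanned by the vertices with $h\in[jn-D,(j+1)n+D]$. The components of the $F_j$ cover the tree and have no triple intersections. Their nerve is therefore a tree $\mathcal T$, which we orient by increasing $j$. Send a vertex $x$ with $\lambda(x)\in[jn,(j+1)n)$ to the component of $F_j$ containing $f(x)$. For large $D$, this is a map of the required kind. Its sites are the edges along which $\lambda$ passes a multiple of $n$, so $k$ is bounded.

The edges of $\mathcal T$ are the components of the forests $F_j\cap F_{j+1}$. An element stabilizing two of them fixes the segment between them, which has at least two edges, and so is trivial. Collapsing these components exhibits their stabilizers as vertex groups of a splitting over quasiconvex subgroups. They are thus quasiconvex by Proposition 1.2 of Bowditch (1998). ∎

Fix a cut. Write $T=T_0+PR$, where $T_0$ consists of the edges that are not sites, $P$ leads from the tail of a site to the site, and $R$ leads from a site to its head. Whenever $\operatorname{Det}(1-zT_0)>0$, define the $k\times k$ **return operator** $A=A(z):=zR(1-zT_0)^{-1}P$. Then
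$$\operatorname{Det}(1-zT)=\operatorname{Det}(1-zT_0)\operatorname{Det}(1-A).\tag{5.1}$$

Let $B_i$ be the stabilizers of representatives of the edge orbits of $\mathcal T$. Choose the representatives of the sites over these edges. The equivariant operators that preserve the sites over each edge form the algebra
$$\mathcal B:=\bigoplus_iM_{k_i}(\mathcal NB_i)\subset\mathcal M:=M_k(\mathcal N\Gamma).$$
Conjugation by $\zeta^{-\text{height}}$, for $|\zeta|=1$, is a trace-preserving circle action that fixes $\mathcal B$ and sends $A$ to $\zeta A$. In particular, $\log\operatorname{Det}(1-A)=\Phi(A)$.

For $L\trianglelefteq\Gamma$, a subscript $L$ will denote the same construction over $\Gamma/L$, with the trace of that group. Equation (5.1) still holds. Define the **capacity**
$$\operatorname{cap}A_L:=\inf\{\Psi(XA_LX^{-1}):X\in\mathcal B_L\text{ positive and invertible}\}.$$
This is a relative of the capacity of Gurvits (2004), which Mai and Speicher (2024) related to determinants of semicircular elements. We give two lower bounds in terms of it. Both lose a multiple of $k$, which will be negligible for sparse cuts.

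**Lemma 5.2.** *If $L$ is generated by elements that fix vertices of $\mathcal T$ and meets each $B_i$ in a finite-index subgroup, then $\log\operatorname{Det}(1-A_L)\ge\operatorname{cap}A_L-k/2$.*

*Proof.* The quotient $L\backslash\mathcal T$ is a tree. We omit the subscript $L$. Let $H_e$ be the space of functions on the sites over an edge $e$, and let $H_v:=\bigoplus_{e\ni v}H_e$. For each $v$, the operator $A$ maps the outgoing part of $H_v$ to its incoming part.

Put $c:=(1+AA^*)^{-1/2}$, $s:=cA$ and $Y:=c-s$. These operators are bounded. Moreover, $Y^*Y=\sum_vq_v$, where $q_v$ acts on $H_v$ and $q:=\bigoplus_vq_v=(c,-s)^*(c,-s)$. For $\varepsilon>0$, let $Q:=Y^*Y+\varepsilon$ and $G:=Q^{-1}$. Write $G_v$ and $G_e$ for the compressions of $G$. As for decomposable Gaussian models (Lauritzen, 1996),
$$Q=\sum_vG_v^{-1}-\sum_eG_e^{-1}.\tag{5.2}$$

To verify this, take $f\in H_{e_0}$ and put $u:=Gf$. Let $e(v)$ be the edge at $v$ nearest to $e_0$, and let $f_v:=G_{e(v)}^{-1}u|_{e(v)}$. The vectors $u$ and $Gf_v$ agree on $H_{e(v)}$. Their images under $Q$ vanish on the side of $e(v)$ containing $v$. Since $Q\ge\varepsilon$, they agree on that side, so $G_v^{-1}u|_{H_v}=f_v$. The map $v\mapsto e(v)$ takes the value $e_0$ twice and every other value once. Thus the right side of (5.2) sends $u$ to $f$.

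Let $\widehat G:=\bigoplus_vG_v$ and $X:=\bigoplus_eG_e\in\mathcal B$. By (5.2), the derivative in $\varepsilon$ of $\log\operatorname{Det}X-\log\operatorname{Det}\widehat G$ is $\operatorname{Tr}(QG^2)=\operatorname{Tr}G$. Comparison as $\varepsilon\to\infty$ gives
$$\log\operatorname{Det}Q=\log\operatorname{Det}X-\log\operatorname{Det}\widehat G.$$

Put $Z:=q+(X^{-1}\oplus X^{-1})$. Then $\operatorname{Tr}(Z\widehat G)=\operatorname{Tr}(Y^*YG)+2k\le3k$. These operators act in dimension $2k$, so the inequality $\log x\le x-1$ gives $\log\operatorname{Det}Z+\log\operatorname{Det}\widehat G\le k$. Also,
$$\log\operatorname{Det}Z=\log\operatorname{Det}(1+cXc+sXs^*)-2\log\operatorname{Det}X .$$
Therefore
$$\log\operatorname{Det}Q\ge\log\operatorname{Det}(cXc+sXs^*)-\log\operatorname{Det}X-k\ge2\log\operatorname{Det}c+2\Psi(X^{-1/2}AX^{1/2})-k .$$
Let $\varepsilon\downarrow0$. ∎

For finite covers, we use invariant theory. Let $w$ be a vector in a finite-dimensional rational representation of a connected complex reductive group, with a norm invariant under a maximal compact subgroup. Let $\Pi_n$ be the orthogonal projection onto the invariants of the $n$th tensor power. If $w$ is a critical point of the norm on its orbit, then
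$$\limsup_{n\to\infty}\|\Pi_nw^{\otimes n}\|^{1/n}=\|w\|.\tag{5.3}$$
This combines the Kempf–Ness theorem with a theorem of Zhang (1994); see Franks and Walter (2020). Kempf–Ness theory was applied to tensor networks by Acuaviva et al. (2023).

**Lemma 5.3.** *Suppose that $T_0$ has no cycles, and take $z=1$. For each finite-index $N\trianglelefteq\Gamma$, there is a pair $(H,\psi)$, with $\eta|_H$ factoring through $\psi$, such that*
$$\frac1{[\Gamma:H]}\int\log|\det(1-T_\chi)|\,d\chi\ge\operatorname{cap}A_N-2k .$$

*Proof.* Realize the action on $\mathcal T$ by a finite graph of spaces $M$, and let $M_N$ be the cover corresponding to $N$. The matrix $A_N$ acts on $V=\bigoplus_oV_o$, where $o$ runs over the edge spaces of $M_N$. Put $\nu:=\dim V=k[\Gamma:N]$. Use deck transformations to identify all edge spaces over the $i$th edge space of $M$. This identifies the corresponding $V_o$ with a single space $U_i$. Each element of $\mathcal B_N$ acts by the same matrix on all these copies of $U_i$.

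Cut $n$ copies of $M_N$ along their edge spaces. Reglue them by a permutation that preserves $i$, and attach a unit complex number to each new edge space. We obtain a finite cover of $M$ with a character. Its twisted determinant is $\det(1-WA_N^{\oplus n})$, where $W$ permutes the summands and multiplies them by those numbers. The operators $W$ form a compact group.

Since each $W$ commutes with $\mathcal B_N$, these determinants do not change if we replace $A_N$ by a point in the closure of its $\mathcal B_N^\times$-conjugacy class. Choose such a point $A$ minimizing $\det(1+AA^*)$. It commutes with deck transformations. Criticality therefore implies that $AA^*(1+AA^*)^{-1}$ and $A^*A(1+A^*A)^{-1}$ have the same compression to every $V_o$.

The group $\mathbf G:=\prod_{i,j}GL(\Lambda^jU_i)$ acts on the exterior algebra $\Lambda V=\bigotimes_o\Lambda V_o$, and by conjugation on its endomorphisms. The endomorphism $w:=\Lambda A$ has squared Hilbert–Schmidt norm $\det(1+AA^*)$. For $S\ge0$, Wick's formula shows that the state with density $\Lambda S/\det(1+S)$, restricted to the degree-preserving operators on $\Lambda V_o$, depends only on the compression of $S(1+S)^{-1}$ to $V_o$. Hence $\operatorname{tr}\big(h(ww^*-w^*w)\big)=0$ for every $h$ in the Lie algebra of $\mathbf G$. That is, $w$ is critical.

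By Schur–Weyl duality, the commutant of $\mathbf G$ on $(\Lambda V)^{\otimes n}$ is spanned by the permutations of factors that preserve $i$, multiplied by projections that prescribe the degree in each factor. This is the span of the $\Lambda W$, since the phases separate degrees and the signs depend only on degrees. Schur orthogonality gives $\int|\operatorname{tr}(Y\,\Lambda W)|^2\,dW\ge2^{-n\nu}\|Y\|^2$ for every $Y$ in this span. Take $Y:=\Pi_nw^{\otimes n}$, for which $\operatorname{tr}(Y\,\Lambda W)=\det(1+WA^{\oplus n})$. Then for some $W$,
$$|\det(1-WA^{\oplus n})|\ge2^{-n\nu/2}\,\|\Pi_nw^{\otimes n}\| .$$

Keep the permutation of this $W$ and vary its phases. The determinant is a polynomial whose partial degrees sum to at most $n\nu$. By Mahler's inequality, the mean logarithm of its modulus is at least the logarithm of its maximum minus $n\nu\log2$. Since $\frac32\log2<2$, equation (5.3) gives the required bound for a suitable $n$. If the cover is disconnected, take its best component. ∎

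**Proposition 5.4.** *There are finite-index subgroups $N_n\trianglelefteq\Gamma$, eventually contained in every finite-index subgroup, with the following property. If $L_n\trianglelefteq\Gamma$ satisfy $L_n\le N_n$ and $L_n\cap B_i=N_n\cap B_i$ for all $i$, then*
$$\liminf_{n\to\infty}\operatorname{cap}A_{L_n}\ge\Phi(A)$$
*for every $z$ at which all these operators are defined.*

*Proof.* We first choose $N_n$. Fix indices $i_0,\dots,i_s=i_0$ and elements $g_1,\dots,g_s$ with $g_j\notin B_{i_j}$ whenever $i_{j-1}=i_j$. There is a finite set $S\ni1$ such that
$$g_1b_1\cdots g_sb_s\ne1\qquad\text{whenever }b_j\in B_{i_j}\text{ and }b_1,\dots,b_{s-1}\notin S.\tag{5.4}$$
Indeed, a relation gives a cycle in the relative Cayley graph. A shortest subcycle returning to the same peripheral coset has some $b_j$, with $j<s$, as an isolated component. Isolated components have bounded word length by Lemma 2.27 of Osin (2006).

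Enumerate these patterns. By (F3), followed by the residual finiteness supplied by (F1), we can choose $N_n$ inside all subgroups of index at most $n$ with the following property. For the first $n$ patterns, the product in (5.4) avoids $N_n$ whenever $b_1,\dots,b_{s-1}\notin SN_n$.

Pass to a subsequence along which the capacities tend to their lower limit $c$, which we may assume finite. Choose positive invertible $X_n\in\mathcal B_{L_n}$ with $\Psi(X_nA_{L_n}X_n^{-1})\to c$. We work in the tracial ultraproduct of the $\mathcal M_{L_n}$, taking limits along the ultrafilter. It contains $\mathcal M$ and the ultraproduct $\mathcal B^\omega$ of the $\mathcal B_{L_n}$. Sequences with tight singular-value distributions represent affiliated operators. In particular, $A_{L_n}$ represents $A$, and $X_nA_{L_n}X_n^{-1}$ represents an operator $\widetilde A$ with $\Psi(\widetilde A)\le c$.

*Mixing.* Call a matrix unit times a group element a *letter* if it is not in $\mathcal B$. An element of $\mathcal B^\omega$ orthogonal to $\mathcal B$ has a representing sequence whose Fourier coefficients vanish on the image of any prescribed finite set. By the choice of $N_n$, then, every word
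$$w=\gamma_1x_1\gamma_2\cdots x_{s-1}\gamma_s,$$
with letters $\gamma_j$ and $x_j\in\mathcal B^\omega\ominus\mathcal B$, is orthogonal to $\mathcal B^\omega$. Thus $\mathcal M$ and $\mathcal B^\omega$ generate the amalgamated free product $\mathcal P:=\mathcal M*_{\mathcal B}\mathcal B^\omega$. The circle action extends to $\mathcal P$, fixing $\mathcal B^\omega$.

Write $E_{\mathcal B}$ for conditional expectation onto $\mathcal B$. For a letter $\gamma=e_{ab}\,g$ and $y\in\mathcal B$, malnormality gives $E_{\mathcal B}(\gamma^*y\gamma)=\operatorname{Tr}(y_{aa})\,e_{bb}$. For positive $y\in\mathcal B^\omega$, freeness now gives
$$E_{\mathcal B^\omega}(w^*yw)=E_{\mathcal B}\big(\gamma_s^*\cdots E_{\mathcal B}(\gamma_1^*E_{\mathcal B}(y)\gamma_1)\cdots\gamma_s\big)\le C_w\operatorname{Tr}y .$$
Hence, for fixed $x,x'\in\mathcal B^\omega$, we have $\|pxwx'p\|_2^2\le C(\operatorname{Tr}p)^2$ for all projections $p\in\mathcal B^\omega$. The elements $xwx'$ span a dense subspace of $L^2(\mathcal P)\ominus L^2(\mathcal B^\omega)$. So for every $Z\in\mathcal P$ orthogonal to $\mathcal B^\omega$, and orthogonal projections $p_i\in\mathcal B^\omega$,
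$$\Big\|\sum_ip_iZp_i\Big\|_2\to0\qquad\text{as }\max_i\operatorname{Tr}p_i\to0.\tag{5.5}$$

*Triangular forms.* Let $h_n$ be the increasing rearrangement of $\log X_n$ on $(0,k)$. Call $t$ a *break* if $h_n(t+\delta)-h_n(t-\delta)\to\infty$ for every small $\delta>0$. Include $0$ and $k$ as breaks. The breaks form a closed set.

At a break $t$, let $e$ and $f$ be represented by the spectral projections $\mathbf 1\{\log X_n\le h_n(t-\delta)\}$ and $\mathbf 1\{\log X_n\ge h_n(t+\delta)\}$. Tightness gives $fAe=0=e\widetilde Af$. Letting $\delta\downarrow0$, we obtain increasing projections $p(t)\in\mathcal B^\omega$ of trace $t$. The operators $A$ and $\widetilde A$ are triangular with respect to them, in opposite directions.

For consecutive breaks $t<t'$, call $p:=p(t')-p(t)$ an *atom*. The $h_n$ have bounded oscillation on compact subintervals of $(t,t')$. After multiplication by scalars, the $X_n$ therefore define an invertible affiliated operator on $p$ that conjugates $Y:=pAp$ to $\widetilde Y:=p\widetilde Ap$. This operator and its inverse are bounded off subspaces of dimension $\delta$, for any $\delta>0$. By (2.1), for every $b>1$ and $m\ge1$,
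$$m\Phi(Y)\le\Psi(Y^m)\le m\Psi(\widetilde Y)+C_\delta+2\delta m\log b+m\Psi(Y/b).$$
Divide by $m$, and let $m\to\infty$, $\delta\to0$ and $b\to\infty$, in that order. We get $\Phi(pAp)\le\Psi(p\widetilde Ap)$.

Choose increasing finite sets of breaks, containing $0$ and $k$, whose union is dense among the breaks and contains the endpoints of all atoms. Let $E_j$ take block-diagonal parts for the $j$th partition. Let $q_j$ be the sum of its blocks that are not atoms. By (2.1) and (2.2),
$$\Phi(A)\le\Psi(\widetilde A)+\Psi(q_jE_jA).\tag{5.6}$$
It remains to show that the last term tends to 0. Since $\Psi(E_jA/b)\le\Psi(A/b)\to0$ as $b\to\infty$, it suffices to show that $q_jE_jA\to0$ in measure.

*The diffuse part.* The $q_j$ decrease to a projection $q$ under which the chain $p(t)$ has no atoms. On $\mathcal P$, the conditional expectations $E_j$ converge pointwise in $L^2$ to a conditional expectation $E$. Because $A$ may be unbounded, we use a factorization in the manner of Arveson (1967).

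Put $C:=(1+AA^*)^{-1/2}$, so $0<\operatorname{Det}C\le1$. Gram–Schmidt orthogonalization in the fixed algebra of the circle action gives unitaries $U_j$ such that $Y_j:=U_jC$ is triangular for the $j$th partition, in the same direction as $A$, with positive diagonal blocks. Thus $0\le E_jY_j\le1$ and $\operatorname{Det}E_jY_j=\operatorname{Det}C$.

Let $U$ be a weak limit point of the $U_j$, and put $Y:=UC$. Then $Y$ is triangular for every partition, and $EY\ge0$. For a non-zero projection $e$ in the range of $E$, Jensen's inequality gives
$$\operatorname{Tr}(eY)\ge\inf_j\operatorname{Tr}(eE_jY_j)\ge\operatorname{Tr}(e)\,(\operatorname{Det}C)^{1/\operatorname{Tr}e}>0 .$$
Hence $EY$ is injective.

The operator $Z:=YA=U(CA)$ is bounded. The circle action multiplies it by $\zeta$, so it is orthogonal to $\mathcal B^\omega$. By (5.5), $qEZ=0$. Triangularity gives $E_jZ=(E_jY)(E_jA)$. Each $E_jY$ is injective: a triangular operator with a non-zero kernel has a kernel of at least that dimension in each finer block-diagonal part, and hence in their limit $EY$. Inversion is continuous in measure, so
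$$q_jE_jA\to q(EY)^{-1}EZ=0$$
in measure. Together with (5.6), this proves $\Phi(A)\le c$. ∎

The estimate (5.5) is a form of the malnormality argument of Popa (1983).

## 6. Finite Covers

**Proposition 6.1.** *Theorem 3.3 holds for finitely generated free groups.*

*Proof.* We verify (4.1) for a graded matrix $T$ over a free group. If $T$ has no cycles, then $\Phi(T)=0$. Otherwise, its grading $\varphi$ is a non-zero wall class. Lemma 5.1 gives cuts over subgroups of arbitrarily large index $m$, with $k$ bounded and with no cycles in $T_0$. By (5.1), the return operator at $z=1$ satisfies $\Phi(A)=m\Phi(T)$.

Apply Proposition 5.4 with $L_n=N_n$, and then Lemma 5.3. We obtain pairs $(H,\psi)$ for which the normalized mean of $\log|\det(1-T_\chi)|$ is at least $\Phi(T)-2k/m-o(1)$. Since $\varphi$ factors through $\psi$, that mean equals the normalized mean of $\Phi(T_\chi)$. Let $m\to\infty$. ∎

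We now reduce the general case to this one. For the induction, it is important that $\Gamma'$ below not depend on $N$.

**Proposition 6.2.** *Let $T$ be an ordered matrix over a special group $\Gamma$, and let $\varepsilon>0$. There is a finite-index subgroup $\Gamma'$ such that every finite-index $N\le\Gamma'$ contains some $L\trianglelefteq\Gamma'$ with $\Gamma'/L$ virtually free and*
$$\Phi\big((\operatorname{res}_{\Gamma'}T)_L\big)\ge[\Gamma:\Gamma']\big(\Phi(T)-\varepsilon\big).$$

*Proof.* We induct on the length of the list $\xi_1,\dots,\xi_r$ that orders $T$. If $r=0$, then $\Phi(T)=0$, and finite quotients suffice. Otherwise, we may assume $\xi_1\ne0$.

By Lemma 5.1, after passing to a finite-index subgroup, $T$ has a cut for which $\eta$ is a positive multiple of $\xi_1$ and takes even values. Let $T^\circ$ consist of the edges that are not sites. It is ordered by $\xi_2,\dots,\xi_r$.

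Realize the action by a finite graph $M$ of aspherical spaces. Map the graph of $T$ to $M$ so that $T^\circ$ lies in the vertex spaces and each site crosses one edge space positively. Call an edge space *even* or *odd* according to its height.

*Retractions.* Let $K$ be an even edge group, and fill the odd edge groups deeply. By (F1) and (F2), $K$ embeds quasiconvexly in a virtually special quotient. Take a special finite-index subgroup of that quotient, and a virtual retraction onto its intersection with $K$. This special subgroup is torsion-free, whereas the odd edge groups have finite images. Pulling back, we obtain a finite-index $Y\le\Gamma$ and a retraction $Y\to Y\cap K$ that kills the intersection of $Y$ with every conjugate of every odd edge group. Taking preimages gives such a retraction onto any finite-index subgroup of $Y\cap K$. (Compare the trivial wall projections of Haglund and Wise (2012).)

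Consequently, $M$ has a finite regular cover $M_1$ with the following property. Each even edge space $S$ of $M_1$ is also an edge space of a finite cover $Y_S$ of $M$ that retracts onto $S$, and this retraction is null-homotopic on every odd edge space of $Y_S$.

*A sparse cut.* Let $M_m$ be the connected $m$-fold cyclic cover of $M_1$ determined by $\eta$. The tree edges of height 0 project to boundedly many edge spaces of $M_m$. Every cycle in $M_m$ that crosses an edge space crosses one of these.

For each such edge space $S$ that is crossed by a cycle, cut $M_m$ and a copy of $Y_S$ along $S$, and reglue them crosswise. A power of that cycle lifts to $Y_S$ and crosses $S$, always positively. So $S$ does not separate $Y_S$. We obtain a connected cover $M^*$ of $M$, of degree $\deg M_m+O(1)$. The retractions define a map $\pi:M^*\to M_m$ that is onto on fundamental groups.

Apply the induction hypothesis, with $\varepsilon/2$, to $T^\circ$ over $\pi_1M_m$. Let $\widehat M\to M_m$ be the resulting cover, with group $\widehat\Gamma$. Let $M'\to M^*$ be its pullback by $\pi$, with group $\Gamma'$. Thus, we have an epimorphism $\pi:\Gamma'\to\widehat\Gamma$.

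Define a new cut for $T':=\operatorname{res}_{\Gamma'}T$ by keeping only the edges that lie over odd edge spaces of the inserted $Y_S$, and collapsing all others. From now on, $k$, $B_i$, $T'_0$ and $A(z)$ refer to this cut. By construction, $\pi$ kills every $B_i$. With $a:=[\Gamma:\widehat\Gamma]$ and $b:=[\Gamma:\Gamma']$, we have
$$a/b=1-O(1/m),\qquad k/b=O(1/m),\tag{6.1}$$
with constants independent of $\widehat M$.

A cycle that crosses an edge space of $M^*$ must visit an inserted piece. Since parities alternate, it crosses an odd edge space there. Hence every cycle of $T'_0$ lies in a single vertex space of $M'$. By block triangularity, $\Phi(T'_0)=b\,\Phi(T^\circ)$. Integrating (5.1) now gives
$$\int_{|z|=1}\Phi(A(z))\,dz=b\big(\Phi(T)-\Phi(T^\circ)\big).\tag{6.2}$$

*The quotients.* Take $N_n\trianglelefteq\Gamma'$ from Proposition 5.4. By the choice of $\widehat\Gamma$, there is $J_n\trianglelefteq\widehat\Gamma$, contained in the normal core of $N_n$ in $\Gamma$, with $\widehat\Gamma/J_n$ virtually free and
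$$\Phi\big((\operatorname{res}_{\widehat\Gamma}T^\circ)_{J_n}\big)\ge a\big(\Phi(T^\circ)-\varepsilon/2\big).$$
Let $L_n$ be generated by the intersections of $N_n\cap\pi^{-1}J_n$ with all the vertex stabilizers of the new cut. Since $\pi$ kills $B_i$, we have $L_n\cap B_i=N_n\cap B_i$.

The group $\Gamma'/L_n$ is the fundamental group of a finite graph of groups with finite edge groups. Its vertex groups are finitely generated subgroups of $(\Gamma'/N_n)\times(\widehat\Gamma/J_n)$, so they are virtually free. Hence $\Gamma'/L_n$ is virtually free.

The cover $M'$ contains a copy of every vertex space of $\widehat M$. On the group of such a copy, $\pi$ is conjugation by an element of $\Gamma$. Because $J_n$ lies in the normal core of $N_n$, the subgroups $L_n$ and $\pi^{-1}J_n$ agree there. The corresponding diagonal blocks of $(T'_0)_{L_n}$ thus contribute to $\Phi$ exactly what they contribute over $\widehat\Gamma/J_n$. The other blocks contribute non-negatively. Therefore
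$$\Phi\big((T'_0)_{L_n}\big)\ge a\big(\Phi(T^\circ)-\varepsilon/2\big).$$

For a.e. $z$, all the return operators are defined. Combining (5.1), Lemma 5.2, Proposition 5.4, Fatou's lemma and (6.2), we obtain
$$\liminf_{n\to\infty}\Phi(T'_{L_n})\ge a\big(\Phi(T^\circ)-\varepsilon/2\big)+b\big(\Phi(T)-\Phi(T^\circ)\big)-k/2 .$$
By (6.1), the right side exceeds $b(\Phi(T)-\varepsilon)$ if $m$ was chosen large enough. Finally, $L_n\le N_n$ is eventually contained in any given finite-index $N$. ∎

*Proof of Theorem 3.3.* By Lemma 4.3, it suffices to prove (4.1) for an ordered $\kappa\times\kappa$ matrix $T$ over a special group $\Gamma$. Fix $\varepsilon>0$ and $n\ge1$. By Proposition 6.2, a finite-index subgroup $\Gamma''$ maps onto a free group $F$ in such a way that the image $T_F$ of $\operatorname{res}_{\Gamma''}T$ satisfies $\Phi(T_F)\ge[\Gamma:\Gamma''](\Phi(T)-\varepsilon)$.

Since $\Phi(T_F^n)=n\Phi(T_F)$, some $z$ on the unit circle satisfies $\log\operatorname{Det}(1-zT_F^n)\ge n\Phi(T_F)$. Apply Proposition 6.1 to the injective matrix $1-zT_F^n$, and pull the resulting pair back to $\Gamma$. This gives $(H,\psi)$ with
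$$\frac1{[\Gamma:H]}\int\log|\det(1-zT_\chi^n)|\,d\chi\ge n\big(\Phi(T)-2\varepsilon\big).$$
Each eigenvalue $\lambda$ of $T_\chi$ satisfies $\log|1-z\lambda^n|\le n\log^+|\lambda|+\log2$. Hence
$$\frac1{[\Gamma:H]}\int\Phi(T_\chi)\,d\chi\ge\Phi(T)-2\varepsilon-\frac{\kappa\log2}n .$$
Letting $n\to\infty$ and $\varepsilon\to0$ proves (4.1). ∎
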